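# Distributed Lower Bounds for Bounded-Frequency Set Cover and Bounded-Arboricity Dominating Set

Claude

*Autonomous unpublished manuscript*

**Abstract.** Weighted Set Cover with frequency $f$ can be $f$-approximated in $O(f\log n)$ rounds of the CONGEST model. Because local computation is free in this model, NP-hardness does not show that a ratio near $f$ is necessary. This paper shows it unconditionally. For all fixed $f\ge 3$ and $\varepsilon>0$, every $(f-1-\varepsilon)$-approximation algorithm takes $n^{1/(\log\log n)^{O(1)}}$ rounds, even on networks of diameter 8. The same bound holds for $(\alpha-1-\varepsilon)$-approximating Weighted Dominating Set in graphs of arboricity $\alpha\ge3$. The best ratios achievable in polylogarithmically many rounds are therefore between $f-1$ and $f$ for the first problem, and $(1\pm o(1))\alpha$ for the second. The lower bounds apply to randomized and quantum algorithms.

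## 1 Background and results

Fast distributed algorithms for covering problems typically achieve the same approximation ratios as polynomial-time sequential algorithms. In the sequential setting, NP-hardness explains these ratios. In the distributed setting it does not, since a node may spend exponential time between rounds. With unbounded messages, this freedom gives $(1+\varepsilon)$-approximations for all covering integer programs in polylogarithmically many rounds [8, 13]. Bachrach et al. [1] ask whether the sequential ratios can also be beaten with short messages. This paper answers that question, to first order in the ratio, for two basic problems.

The model is CONGEST. The network has $n$ nodes with distinct identifiers. In each synchronous round, every link carries $O(\log n)$ bits in each direction. Local computation is unrestricted, and the nodes may share random bits. In the quantum version, links carry qubits and the nodes may share entanglement.

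A *$\rho$-approximation algorithm* is one that meets either of two guarantees:

- With probability at least $2/3$, its output is feasible and has weight at most $\rho\cdot\mathrm{OPT}$.
- Its output is always feasible and has expected weight at most $\rho\cdot\mathrm{OPT}$.

Logarithms are in base 2, and $[a]=\{1,\dots,a\}$.

### 1.1 Set Cover with bounded frequency

An instance of Weighted Set Cover has *frequency* $f$ if each element lies in at most $f$ sets. It is convenient to call the sets *vertices* and the elements *edges*. The problem then reads:

> *Given a vertex-weighted hypergraph whose edges have size at most $f$, find a minimum-weight set of vertices that meets every edge.*

Parallel edges are allowed. The network is the incidence graph, with a node for each vertex and a node for each edge, as in [5].

**Related work.** Sequential $f$-approximation algorithms are due to Bar-Yehuda and Even [4] and Hochbaum [14]. Dinur, Guruswami, Khot and Regev [9] prove that ratio $f-1-\varepsilon$ is NP-hard. Khot and Regev [16] derive hardness $f-\varepsilon$ from the Unique Games Conjecture. In CONGEST, Ben-Basat, Even, Kawarabayashi and Schwartzman [5] achieve ratio $f$ in $O(f\log n)$ rounds. For constant $f$ and $\varepsilon$, they achieve ratio $f+\varepsilon$ in $O(\log\Delta/\log\log\Delta)$ rounds, where $\Delta$ is the maximum degree.

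**Distributed lower bounds.** Any constant ratio requires $\Omega(\sqrt{\log n/\log\log n})$ rounds, even with unbounded messages [17]. Larger bounds for CONGEST come from communication complexity, following Peleg and Rubinovich [19]. Exact Vertex Cover [7] and exact Dominating Set [1] require $\tilde\Omega(n^2)$ rounds. For unweighted graphs, Censor-Hillel [6] recently gave a $(1+\varepsilon)$-approximation for Vertex Cover in $O(n\log n/\varepsilon)$ rounds.

Bachrach et al. [1] prove hardness of approximation for distance-2 domination. For ordinary weighted domination, their bound holds only against a restricted class of algorithms. They also identify an obstacle. If Alice and Bob each cover their own side of a cut optimally, the union is a 2-approximation, so the usual two-party reduction cannot rule out any larger ratio. Efron, Grossman and Khoury [11] use more parties to improve the bounds for Maximum Independent Set. None of these results excludes a polylogarithmic-round 2-approximation for every fixed frequency $f$.

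**New result for Set Cover.** Section 3 proves that ratio $f-1-\varepsilon$ requires $n^{1/(\log\log n)^{O(1)}}$ rounds, for all fixed $f\ge3$ and $\varepsilon>0$ (Theorem 1). The ratio of [5] is thus optimal up to an additive 1.

### 1.2 Dominating Set with bounded arboricity

In Weighted Dominating Set, the input is the network itself, with weights on the nodes. The goal is a minimum-weight set that contains each node or one of its neighbors. The *arboricity* $\alpha$ is the least number of forests that cover the links.

**Related work.** Dory, Ghaffari and Ilchi [10] give a deterministic $(2\alpha+1)(1+\varepsilon)$-approximation, and a randomized algorithm with expected ratio $\alpha+O(\log\alpha)$. They observe that the latter ratio is optimal to first order if nodes are restricted to polynomial time, because ratio $\alpha-1-\varepsilon$ is NP-hard [3].

**New result for Dominating Set.** Section 4 removes both the restriction on the nodes and the complexity assumption (Theorem 2).

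| problem | ratio | rounds | where |
|---|---|---|---|
| Weighted Set Cover, frequency $f$ | $f+\varepsilon$ | $O(\log\Delta/\log\log\Delta)$ | [5] |
| | $f$ | $O(f\log n)$ | [5] |
| | any constant | $\Omega(\sqrt{\log n/\log\log n})$ | [17] |
| | $f-1-\varepsilon$ | at least $n^{1/(\log\log n)^{O(1)}}$ | here |
| Weighted Dominating Set, arboricity $\alpha$ | $(2\alpha+1)(1+\varepsilon)$ | $O(\varepsilon^{-1}\log\Delta)$ | [10] |
| | $\alpha+O(\log\alpha)$ | $O(\alpha\log\Delta)$ | [10] |
| | any constant | $\Omega(\log\Delta/\log\log\Delta)$ | [10] |
| | $\alpha-1-\varepsilon$ | at least $n^{1/(\log\log n)^{O(1)}}$ | here |

*Table 1. Upper and lower bounds in CONGEST.*

The theorems do not decide the ratios in $[f-1,f)$, and in particular say nothing about $f=2$. They also use weights in an essential way.

### 1.3 Techniques

The hard network holds a constant number of two-party Set Disjointness instances, of rapidly increasing sizes. Each instance has its own cut, and that cut is small compared with that instance. The optimum is small when all the instances intersect and large when all are disjoint. No single cut has to account for the whole gap, which is how the factor-2 obstacle is avoided. A hybrid argument then changes the instances one at a time. Hybrid arguments are standard; see [15] for one in a streaming lower bound.

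The edges are modeled on those of Dinur et al. [9]. From that work come the use of many layers, the edges with $f-1$ vertices in one layer and one in another, and the disjoint-sets argument of Lemma 2. Their long codes have exponential size, which is too large here. Lemma 1 replaces them by a set system of nearly polynomial size, and with it no PCP is needed. The lemma uses nearly orthogonal directions in a grid, as do the Ruzsa–Szemerédi graphs of Fischer et al. [12]. Error-correcting codes were first used to create gaps in CONGEST, to this author's knowledge, in [1]. The step from Set Cover to Dominating Set follows Bansal and Umboh [3].

## 2 Two set systems

Throughout this section, $r\ge2$ and $b\ge2$ are fixed integers and $\gamma=1/b$.

### 2.1 Covering all but a few labels

In the first system, each label lies in about a $1/r$ fraction of the sets. Even so, every dense subfamily contains $r$ sets that together miss only a constant number of labels.

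The proof uses two known facts about a uniformly random point $x$ of a unit cube of any dimension.

- **Poincaré inequality** (see [18]). If $\psi$ is 1-Lipschitz in the Euclidean norm, then $\operatorname{Var}\psi(x)\le1$.
- **Cube slicing** (Ball [2]). For every unit vector $z$, the density of $\langle x,z\rangle$ is at most $\sqrt2$.

**Lemma 1.** *There is an integer $t=t(r,\gamma)\ge1$ with the following property. For every finite set $\Lambda$ with $|\Lambda|\ge4$, there is a family $(F_\omega)_{\omega\in\Omega}$ of subsets of $\Lambda$ such that:*

*(a) $\log|\Omega|=O(\log|\Lambda|\cdot\log\log|\Lambda|)$, with a constant depending only on $r$ and $\gamma$;*

*(b) each $\lambda\in\Lambda$ lies in $F_\omega$ for at most a $1/r+\gamma$ fraction of the indices $\omega$;*

*(c) each $\Omega'\subseteq\Omega$ with $|\Omega'|\ge\gamma|\Omega|$ contains indices $\omega^1,\dots,\omega^r$, not necessarily distinct, with*
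$$|\Lambda\setminus(F_{\omega^1}\cup\dots\cup F_{\omega^r})|\le t.$$

*Proof.* Put
$$\sigma=\frac{\gamma}{5r},\qquad R=\frac r{\sqrt\gamma}+1,\qquad \tau=\Big\lceil\frac{8R^2}{\sigma^2}\Big\rceil,\qquad t=r^2\tau,\qquad d=\lceil4\tau^2\ln|\Lambda|\rceil .$$

Choose unit vectors $z_\lambda\in\mathbb R^d$, for $\lambda\in\Lambda$, with $|\langle z_\lambda,z_{\lambda'}\rangle|\le1/\tau$ whenever $\lambda\ne\lambda'$. Independent uniform vectors from $\{\pm d^{-1/2}\}^d$ have this property with positive probability. Indeed, by Hoeffding's inequality, a given pair fails with probability at most $2e^{-d/(2\tau^2)}\le2/|\Lambda|^2$.

Write a point of $[0,1]^{rd}$ as $x=(x_1,\dots,x_r)$, with each $x_a\in[0,1]^d$. Divide this cube into $\lceil\sqrt{rd}/\sigma\rceil^{rd}$ equal subcubes, called cells. Each cell has diameter at most $\sigma$. Let $\Omega$ be the set of cell centers. This gives (a). Define
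$$F_\omega=\{\lambda:\ \langle\omega_a-\omega_1,z_\lambda\rangle\le\sigma\ \text{ for all }a\in[r]\}.$$

For (b), take $x$ uniform in the cube and let $\omega$ be the center of its cell. Then $\omega$ is uniform in $\Omega$. If $\lambda\in F_\omega$, then $\langle x_a-x_1,z_\lambda\rangle\le3\sigma$ for all $a$, so one of two events occurs.

- The number $\langle x_1,z_\lambda\rangle$ is strictly larger than every other $\langle x_a,z_\lambda\rangle$. By symmetry, this has probability at most $1/r$.
- For some $a\neq1$, the number $\langle x_a-x_1,z_\lambda\rangle$ lies in $[0,3\sigma]$. Condition on $x_1$ and apply cube slicing to each $x_a$. The probability is at most $r\cdot3\sqrt2\,\sigma\le\gamma$.

For (c), let $\psi(x)$ be the distance from $x$ to the union of the cells with centers in $\Omega'$. The function $\psi$ is 1-Lipschitz and vanishes on a set of volume at least $\gamma$. Hence
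$$\gamma\,(\mathbb E\psi)^2\le\operatorname{Var}\psi\le1 .$$

Let $x^i=(x_i,x_{i+1},\dots,x_{i-1})$ be the cyclic shift of $x$ that begins with $x_i$. Each shift preserves volume, so some $x$ satisfies $\sum_{i}\psi(x^i)\le r/\sqrt\gamma$. Fix this $x$. For each $i\in[r]$, choose $\omega^i\in\Omega'$ within distance $R$ of $x^i$. For $i,a\in[r]$, set
$$y_{i,a}=(\omega^i_a-x^i_a)-(\omega^i_1-x^i_1).$$
Then $\|y_{i,a}\|\le2R$.

Suppose that $\lambda$ lies in none of the sets $F_{\omega^i}$. Take $i$ maximizing $\langle x_i,z_\lambda\rangle$, so that $\langle x^i_a-x^i_1,z_\lambda\rangle\le0$ for all $a$. Since $\lambda\notin F_{\omega^i}$, some $a$ has $\langle\omega^i_a-\omega^i_1,z_\lambda\rangle>\sigma$. Subtracting gives $\langle y_{i,a},z_\lambda\rangle>\sigma$.

For a fixed vector $y$ of norm at most $2R$, fewer than $\tau$ labels satisfy $\langle y,z_\lambda\rangle>\sigma$. Otherwise, summing over $\tau$ such labels would give
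$$\tau\sigma<2R\,\Big\|\sum z_\lambda\Big\|\le2R\sqrt{\tau+\tau(\tau-1)/\tau}\le2R\sqrt{2\tau},$$
contrary to $\tau\ge 8R^2/\sigma^2$. There are $r^2$ vectors $y_{i,a}$, so at most $t$ labels are missed. ∎

### 2.2 Catching a few symbols

Let $\Sigma$ be a finite alphabet and let $\Phi=[b]^\Sigma$. For $\varphi\in\Phi$, put $A_\varphi=\{a\in\Sigma:\varphi(a)=1\}$. For uniform $\varphi$, the set $A_\varphi$ contains each symbol independently with probability $\gamma$.

With $t$ as in Lemma 1, let $\ell=\lceil t\,b^t\ln b\rceil$. This number does not depend on $\Sigma$.

**Lemma 2.** *For each $\Phi'\subseteq\Phi$ with $|\Phi'|\ge\gamma|\Phi|$, there is a set $L\subseteq\Sigma$ with $|L|\le\ell$ and the following property. Every $T\subseteq\Sigma\setminus L$ with $|T|\le t$ is contained in $A_\varphi$ for some $\varphi\in\Phi'$.*

*Proof.* Call $T\subseteq\Sigma$ *bad* if $|T|\le t$ and no $A_\varphi$ with $\varphi\in\Phi'$ contains it. The empty set is not bad. Let $T_1,\dots,T_p$ be a maximal collection of pairwise disjoint bad sets, and let $L$ be their union. By maximality, every bad set meets $L$.

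For uniform $\varphi\in\Phi$, the events $T_i\subseteq A_\varphi$ are independent, and each has probability at least $b^{-t}$. None of them occurs when $\varphi\in\Phi'$. Hence $\gamma\le(1-b^{-t})^p$, so $p\le b^t\ln b$ and $|L|\le\ell$. ∎

## 3 Weighted Set Cover

Fix $f\ge3$ and $0<\varepsilon<1$. Constants hidden in asymptotic notation may depend on $f$ and $\varepsilon$, and $n$ is sufficiently large.

### 3.1 The hypergraph

**Constants.** Let $r=f-1$, $b=\lceil8r^2/\varepsilon\rceil$ and $\gamma=1/b$. Take $t$ and $\ell$ from Section 2. Then define, in this order,
$$k=2b(\ell+1),\qquad g=\Big\lceil\log\frac{4k^2t}{\gamma}\Big\rceil,\qquad \kappa=\frac{\gamma}{4k^2(2^gt)^2},\qquad q=\lceil4^{1/\kappa}\rceil .$$

There will be $k$ layers and $K=kg$ Disjointness instances. Layer $j$ is responsible for the instances in $P_j=\{(j-1)g+1,\dots,jg\}$. The alphabet is $\Sigma=[q]^K$, and $\Phi=[b]^\Sigma$. All of these have constant size.

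**Lengths.** Let
$$\mu=\Big\lfloor\frac{\log n}{(\log\log n)^{2k}}\Big\rfloor,\qquad m_j=\mu\,\big\lceil(\log\log n)^2\big\rceil^{\,j-1},\qquad m=m_k,\qquad M_j=2^{m_j}.$$
Each $m_j$ divides $m$, and $m=O(\log n/(\log\log n)^2)$.

**Codes.** For each $j$, fix a code $U_j\subseteq[q]^{m_j}$ of size $M_j$ in which distinct words agree in at most $\kappa m_j$ coordinates. Greedy selection finds such a code. Each chosen word excludes at most $2^{m_j}q^{(1-\kappa)m_j}$ words, and $q^{\kappa}\ge4$.

**Inputs.** An *input* $X$ consists of two sets $X_p^0,X_p^1\subseteq U_j$ for each $j\in[k]$ and each $p\in P_j$. The input is *positive* if $X_p^0\cap X_p^1\ne\emptyset$ for all $p$. It is *negative* if $X_p^0\cap X_p^1=\emptyset$ for all $p$. The construction below is defined for every input, including those of neither kind.

**Sites and blocks.** A *site* is a pair $(s,h)$, consisting of a *side* $s\in\{0,1\}^K$ and a *position* $h\in[m]$.

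For layer $j$, divide $[m]$ into consecutive intervals of length $m_j$. A *block of layer $j$* is specified by one of these intervals together with values for the bits $s_1,\dots,s_{jg}$. It consists of all sites that match. The blocks of each layer partition the sites.

**Labels.** A *label of layer $j$* is an element of $\Lambda_j=\Sigma^{m_j}$, viewed as a $K\times m_j$ matrix over $[q]$. For a position $h\in[m]$, let $\lambda(h)\in\Sigma$ be the column of $\lambda$ whose index is congruent to $h$ modulo $m_j$.

A label $\lambda$ is *legal* for a block of layer $j$ if, for every $p\in P_j$, row $p$ of $\lambda$ belongs to $X_p^{s_p}$. Here $s_p$ is the bit fixed by the block. The other rows are unconstrained.

Let $(F_\omega)_{\omega\in\Omega_j}$ be the family that Lemma 1 gives for $\Lambda_j$. It does not depend on the input.

**Vertices.** For each layer $j$ and each site $(s,h)$, there is a *cloud* of vertices
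$$(j,s,h,\varphi,\omega),\qquad\varphi\in\Phi,\quad\omega\in\Omega_j .$$
Each vertex of layer $j$ has weight $\prod_{i\ne j}|\Omega_i|$. All clouds therefore have the same weight. Let $W$ be the total weight.

**Edges.** A *candidate of layer $j$* is a tuple $(v_1,\dots,v_r,v)$ for which some block $B$ of layer $j$ satisfies two conditions:

- the vertices $v_1,\dots,v_r$ lie in a single cloud of layer $j$, whose site is in $B$;
- $v=(i,s,h,\varphi,\omega)$ for some layer $i<j$ and some site $(s,h)\in B$.

Let $\omega^1,\dots,\omega^r\in\Omega_j$ be the last coordinates of $v_1,\dots,v_r$. The candidate is *present* if every label $\lambda$ that is legal for $B$ satisfies
$$\lambda\in F_{\omega^1}\cup\dots\cup F_{\omega^r}\quad\text{or}\quad\lambda(h)\in A_\varphi. \tag{1}$$

The hypergraph $H(X)$ has an edge $\{v_1,\dots,v_r,v\}$ for each present candidate. Every edge has at most $f$ vertices.

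**Observation 1.** *Layers $1,\dots,j$ contain $2^{O(m_j\log\log n)}$ vertices and candidates in total. In particular, the whole construction has size $n^{o(1)}$. Also $W=n^{o(1)}$.*

*Proof.* Since $\log|\Lambda_i|=O(m_i)$ and $m_i\le\log n$, Lemma 1(a) gives $\log|\Omega_i|=O(m_i\log\log n)$. There are $O(\log n)$ clouds, and $|\Phi|$ is constant. A candidate of layer at most $j$ is an $f$-tuple of vertices from layers at most $j$. Finally, $W=k\,2^Km\,|\Phi|\prod_i|\Omega_i|$, and $m\log\log n=o(\log n)$. ∎

### 3.2 The gap

**Lemma 3.** *If $X$ is positive, then $H(X)$ has a cover of weight at most $(1/r+2\gamma)W$.*

*Proof.* For each $p$, choose $u_p\in X_p^0\cap X_p^1$. Form a $K\times m$ matrix $Y$ whose row $p$ is $u_p$ repeated periodically. For a block $B$, let $\lambda_B$ be the restriction of $Y$ to the interval of $B$. If $B$ is in layer $j$ and $p\in P_j$, then row $p$ of $\lambda_B$ is exactly $u_p$. So $\lambda_B$ is legal for $B$. Moreover, for each position $h$ in the interval, $\lambda_B(h)$ is the column $Y_h$.

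Put the vertex $(j,s,h,\varphi,\omega)$ in the cover if $\lambda_B\in F_\omega$ or $Y_h\in A_\varphi$, where $B$ is the block of layer $j$ containing $(s,h)$. By Lemma 1(b), this takes at most a $1/r+2\gamma$ fraction of each cloud.

Now consider a present candidate with block $B$. Applying (1) to $\lambda_B$ shows that one of its vertices is in the cover. ∎

For negative inputs, the argument extracts a short list of legal labels from each block. The following lemma shows that lists from different layers rarely agree at a site.

**Lemma 4.** *Let $X$ be negative. For each block $B$, let $T_B$ be a set of at most $t$ labels that are legal for $B$. Define*
$$C_j(s,h)=\{\lambda(h):\lambda\in T_B\},$$
*where $B$ is the block of layer $j$ containing $(s,h)$. Then, for any layers $j<j'$ and a uniformly random site,*
$$\Pr\big[C_j(s,h)\cap C_{j'}(s,h)\ne\emptyset\big]\le\frac{\gamma}{2k^2}.$$

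*Proof.* Condition on the interval $I$ of layer $j'$ that contains $h$, and on all bits of $s$ outside $P_{j'}$. Two independent uniform choices remain: the position $h\in I$, and the string $c\in\{0,1\}^{P_{j'}}$ of remaining bits.

Since $j<j'$, the set $C_j(s,h)$ does not depend on $c$. Call it $C(h)$. The block of layer $j'$ depends on $c$ but not on $h$. Call it $B_c$.

Say that $h\in I$ is *ambiguous* if $\lambda(h)=\lambda'(h)$ for some $\lambda\in T_{B_c}$ and $\lambda'\in T_{B_{c'}}$ with $c\ne c'$. Consider any two labels from such lists, and take $p\in P_{j'}$ with $c_p\ne c'_p$. Row $p$ of one label lies in $X_p^0$, and row $p$ of the other lies in $X_p^1$. These sets are disjoint, so the two rows are distinct codewords. The labels therefore agree on at most a $\kappa$ fraction of $I$. Summing over pairs of labels, at most a $(2^gt)^2\kappa$ fraction of the positions are ambiguous.

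If $h$ is not ambiguous, then each symbol of $C(h)$ equals $\lambda(h)$, with $\lambda\in T_{B_c}$, for at most one string $c$. So at most $t$ of the $2^g$ strings produce a common symbol. Altogether the probability is at most
$$(2^gt)^2\kappa+t\,2^{-g}\le\frac{\gamma}{2k^2}.\qquad∎$$

**Lemma 5.** *If $X$ is negative, then every cover of $H(X)$ has weight more than $(1-2\gamma)W$.*

*Proof.* Suppose not. Then some vertex set $S$ of weight at least $2\gamma W$ contains no edge.

Call a cloud *heavy* if $S$ contains at least a $\gamma$ fraction of it. At least a $\gamma$ fraction of the clouds are heavy. The vertices of $S$ in a heavy cloud of layer $j$ use at least a $\gamma$ fraction of the values $\varphi\in\Phi$. They also use at least a $\gamma$ fraction of the values $\omega\in\Omega_j$.

*Step 1: lists.* Let $B$ be a block of layer $j$. Suppose that some site of $B$ has a heavy cloud in layer $j$. By Lemma 1(c), that cloud contains vertices $v_1^B,\dots,v_r^B\in S$ whose sets $F_\omega$ together miss at most $t$ labels. Let $T_B$ consist of the missed labels that are legal for $B$. If $B$ has no such site, let $T_B=\emptyset$. Define $C_j(s,h)$ from these lists as in Lemma 4.

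*Step 2: many sites have many heavy clouds.* Call a site *rich* if at least $\ell+2$ of its $k$ clouds are heavy. Let $\beta$ be the fraction of rich sites. The average number of heavy clouds at a site is at least $\gamma k$, so
$$\gamma k\le(\ell+1)+\beta k=\gamma k/2+\beta k.$$
Hence $\beta\ge\gamma/2$.

*Step 3: two layers agree at each rich site.* Fix a rich site $(s,h)$, and let $i$ be its lowest heavy layer. Let $\Phi'$ be the set of values $\varphi$ used by $S$ in that cloud. Let $L$ be the set that Lemma 2 gives for $\Phi'$.

Take any other heavy layer $j$ at this site, and let $B$ be the block of layer $j$ containing $(s,h)$. The vertices $v_1^B,\dots,v_r^B$ were defined in Step 1.

Suppose that $C_j(s,h)$ is disjoint from $L$. By Lemma 2, some vertex $v=(i,s,h,\varphi,\omega)\in S$ has $C_j(s,h)\subseteq A_\varphi$. Every legal label missed by $v^B_1,\dots,v^B_r$ is in $T_B$, so its column at $h$ lies in $A_\varphi$. Thus the candidate $(v_1^B,\dots,v_r^B,v)$ satisfies (1). It is an edge inside $S$, which is impossible.

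So $C_j(s,h)$ meets $L$ for at least $\ell+1$ layers $j$. Since $|L|\le\ell$, two of these sets have a symbol in common.

*Step 4: contradiction.* By Steps 2 and 3, at least a $\gamma/2$ fraction of the sites have two layers $j<j'$ with $C_j(s,h)\cap C_{j'}(s,h)\ne\emptyset$. By Lemma 4, that fraction is at most $\binom k2\gamma/(2k^2)<\gamma/4$. ∎

### 3.3 The distributed lower bound

**The network.** A few additions turn $H(X)$ into an instance $H^+(X)$ whose network is connected and has a fixed set of nodes.

Assign to each vertex the side of its site. Assign to each candidate the side of its vertex $v_1$. Then:

1. For each side $s$, add a *hub* vertex $z_s$ of weight 1, with side $s$.
2. For each original vertex $v$ with side $s$, add the edge $\{v,z_s\}$, with side $s$.
3. For each pair of distinct sides $s,s'$, add the edge $\{z_s,z_{s'}\}$. Its side is the lexicographically smaller of the two.
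4. Keep one edge for every candidate. If a candidate with side $s$ is not present, its edge is $\{z_s\}$.
5. Add copies of the edge $\{z_{0\cdots0}\}$, with side $0\cdots0$, until the network has exactly $n$ nodes.

Observation 1 ensures that the last step is possible and that all weights lie in $[n]$. The nodes, their identifiers and their weights do not depend on $X$. Every node is within distance 3 of a hub, and any two hubs are at distance 2. So the diameter is at most 8.

The hubs cover all the added edges, and their total weight is $2^K\le W/k\le\gamma W$. By Lemmas 3 and 5, the instance $H^+(X)$ satisfies
$$\begin{aligned}\mathrm{OPT}&\le(1/r+3\gamma)W&&\text{if $X$ is positive,}\\ \mathrm{OPT}&>(1-2\gamma)W&&\text{if $X$ is negative.}\end{aligned}\tag{2}$$

**Theorem 1.** *For every integer $f\ge3$ and every $0<\varepsilon<1$, there is a constant $C$ such that the following holds for all large $n$. Every $(f-1-\varepsilon)$-approximation algorithm for Weighted Set Cover with frequency $f$ takes at least*
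$$n^{1/(\log\log n)^C}$$
*rounds in CONGEST. This holds for randomized and quantum algorithms, on $n$-node networks of diameter at most 8 with weights in $[n]$.*

The proof needs three more lemmas. The first gives each Disjointness instance a small cut. For $p\in[K]$, the *$p$-th cut* assigns a node with side $s$ to Alice if $s_p=0$, and to Bob if $s_p=1$.

**Lemma 6.** *Let $p\in P_j$, and fix all parts of the input other than $X_p^0$ and $X_p^1$.*

*(a) The links at Alice's nodes do not depend on $X_p^1$. The links at Bob's nodes do not depend on $X_p^0$.*

*(b) At most $M_j^{o(1)}$ links cross the $p$-th cut.*

*Proof.* A block of layer $j$ or higher fixes the bit $s_p$. So a candidate of such a layer belongs to the same player as all its vertices and its hub. Whether or not it is present, none of its links crosses the cut.

The set $X_p^0$ affects only candidates of layer $j$ whose block has $s_p=0$. Likewise, $X_p^1$ affects only those whose block has $s_p=1$. This proves (a).

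Every crossing link is incident to a candidate of layer below $j$, or to one of the $O(1)$ edges joining two hubs. For $j=1$, this gives $O(1)$ links. For $j\ge2$, Observation 1 bounds their number by
$$2^{O(m_{j-1}\log\log n)}=2^{O(m_j/\log\log n)}=M_j^{o(1)}.\qquad∎$$

In Set Disjointness, Alice and Bob hold subsets of an $M$-element universe and must decide whether the subsets intersect. Razborov [20] proved that any protocol with error at most $1/3$ exchanges $\Omega(\sqrt M)$ qubits, even with prior entanglement. The bound applies in particular to classical protocols with shared randomness. The hybrid argument needs it in the following standard distributional form.

**Lemma 7.** *Fix $\delta>0$. For all large $M$, there are a distribution $\mathcal D^+$ on intersecting pairs and a distribution $\mathcal D^-$ on disjoint pairs with the following property. Every protocol that exchanges at most $M^{1/3}$ bits or qubits satisfies*
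$$\Pr_{\mathcal D^+}[\text{accept}]-\Pr_{\mathcal D^-}[\text{accept}]\le\delta .$$

*Proof.* Identify a protocol with its vector $\pi$ of acceptance probabilities. With shared randomness, the vectors of the allowed protocols form a convex set.

Consider the game in which one player chooses $\pi$ from the closure of this set. The other player chooses an intersecting pair $x$ and a disjoint pair $y$. The payoff is $\pi(x)-\pi(y)$. If the value is at most $\delta$, then the two marginals of the second player's optimal mixed strategy are the required distributions.

Otherwise, by the minimax theorem, some protocol has $\pi(x)-\pi(y)\ge\delta/2$ for all such $x$ and $y$. Run it $O(\delta^{-2})$ times and compare the fraction of accepting runs with a fixed threshold. This solves Set Disjointness with $O(M^{1/3}/\delta^2)$ communication, contradicting [20]. ∎

Now fix a distributed algorithm. Let $a(X)$ be the probability that, on $H^+(X)$, the nodes it selects have total weight at most $(1-2\gamma)W$.

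**Lemma 8.** *If the algorithm takes at most $2^{\mu/4}$ rounds, then some positive input $X^+$ and some negative input $X^-$ satisfy $a(X^+)-a(X^-)\le\gamma$.*

*Proof.* Apply Lemma 7, with $\delta=\gamma/K$, to each universe $U_j$. For $0\le p\le K$, form a random input as follows. Draw instances $1,\dots,p$ from their distributions $\mathcal D^+$, and the remaining instances from their distributions $\mathcal D^-$, all independently. Let $a_p$ be the expectation of $a(X)$ for this random input.

Fix $p\in P_j$. Suppose that Alice holds $X_p^0$ and Bob holds $X_p^1$. They run the following protocol.

1. Using shared randomness, they draw the instances before $p$ from $\mathcal D^+$ and the instances after $p$ from $\mathcal D^-$.
2. They simulate the algorithm across the $p$-th cut, sending each other the messages on crossing links. By Lemma 6(a), each player knows the links at all of that player's nodes.
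3. Bob sends the total weight of his selected nodes. Alice accepts if the overall weight is at most $(1-2\gamma)W$.

Here $2^{\mu/4}\le M_j^{1/4}$ and $\log n=M_j^{o(1)}$. So, by Lemma 6(b), the protocol exchanges $M_j^{1/4+o(1)}\le M_j^{1/3}$ bits or qubits.

The protocol accepts with probability $a_p$ under $\mathcal D^+$, and with probability $a_{p-1}$ under $\mathcal D^-$. Hence $a_p-a_{p-1}\le\gamma/K$. Summing over $p$ gives $a_K-a_0\le\gamma$. The lemma follows because $a_K$ is an average over positive inputs and $a_0$ is an average over negative inputs. ∎

*Proof of Theorem 1.* Consider an $(r-\varepsilon)$-approximation algorithm. On a positive input, (2) and $\varepsilon\ge8r^2\gamma$ give
$$(r-\varepsilon)\,\mathrm{OPT}\le(1-\varepsilon/r+3r\gamma)W\le(1-10\gamma)W .$$
On a negative input, no feasible output has weight at most $(1-2\gamma)W$.

**Case 1:** *The guarantee holds with probability $2/3$.* Then $a(X)\ge2/3$ on positive inputs, and $a(X)\le1/3$ on negative inputs.

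**Case 2:** *The output is always feasible, and the guarantee holds in expectation.* On positive inputs, Markov's inequality gives
$$a(X)\ge1-\frac{1-10\gamma}{1-2\gamma}\ge8\gamma .$$
On negative inputs, $a(X)=0$.

In both cases, $a(X^+)-a(X^-)>\gamma$ for every positive $X^+$ and every negative $X^-$. By Lemma 8, the algorithm takes more than $2^{\mu/4}$ rounds. For large $n$, this is at least $n^{1/(\log\log n)^{2k+1}}$. ∎

Since the diameter is constant, the same instances can be solved exactly in $O(1)$ rounds with unbounded messages. Constant diameter also lets the nodes compute quantities such as $\Delta$ in $O(1)$ rounds, so giving them such quantities in advance does not affect the theorem.

Combining Theorem 1 with the algorithm of [5] gives the following.

**Corollary 1.** *Fix $f\ge3$, and consider Weighted Set Cover with frequency $f$ and polynomially bounded integer weights. The infimum of the ratios achievable in polylogarithmically many CONGEST rounds lies in $[f-1,f]$.*

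## 4 Weighted Dominating Set

Fix an integer $\alpha\ge3$, and carry out the construction of Section 3.1 with $f=\alpha$. Define a graph $G(X)$ with the following nodes and links.

- **Hubs.** Each side $s$ has a hub $z_s$ of weight 1. Every other hub is linked to $z_{0\cdots0}$.
- **Vertex nodes.** Each vertex of $H(X)$ keeps its weight and is linked to the hub of its side.
- **Candidate nodes.** Each candidate has weight $W$. A present candidate is linked to its vertices. Any other candidate is linked to the hub of its side.
- **Padding.** Leaves of weight $W$ are attached to $z_{0\cdots0}$ until there are $n$ nodes.

Sides are assigned as in Section 3.3.

**Theorem 2.** *For every integer $\alpha\ge3$ and every $0<\varepsilon<1$, there is a constant $C$ such that the following holds for all large $n$. Every $(\alpha-1-\varepsilon)$-approximation algorithm for Weighted Dominating Set in graphs of arboricity at most $\alpha$ takes at least $n^{1/(\log\log n)^C}$ rounds in CONGEST. This holds for randomized and quantum algorithms, on $n$-node graphs of diameter at most 6 with weights in $[n]$.*

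*Proof.* Every node of $G(X)$ is within distance 3 of $z_{0\cdots0}$, so the diameter is at most 6.

To bound the arboricity, order the nodes as follows: first $z_{0\cdots0}$, then the other hubs, then the vertex nodes, then the rest. Each node has at most $\alpha$ earlier neighbors. Put its links to these neighbors in distinct classes from $[\alpha]$. Each class is a forest, since the last node of a cycle would have two earlier neighbors in one class.

Next, the bounds (2) hold for $G(X)$. The hubs together with any cover of $H(X)$ dominate the graph, so Lemma 3 gives the first bound. A dominating set of weight less than $W$ contains no candidate node. Its vertex nodes must therefore cover $H(X)$, so Lemma 5 gives the second bound.

The input affects only the links of candidate nodes, in the same way as in $H^+(X)$. Among the remaining links, only the $O(1)$ links between hubs join different sides. So Lemma 6 holds for $G(X)$. The proofs of Lemma 8 and Theorem 1 use the network only through Lemma 6, the bounds (2), and the fact that the weights lie in $[n]$. They therefore apply to $G(X)$ unchanged. ∎

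Combining Theorem 2 with the randomized algorithm of [10] gives the following.

**Corollary 2.** *Fix $\alpha\ge3$, and consider Weighted Dominating Set with arboricity at most $\alpha$ and polynomially bounded integer weights. The infimum of the ratios achievable in polylogarithmically many CONGEST rounds lies between $\alpha-1$ and $\alpha+O(\log\alpha)$.*
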